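\documentclass[10pt,reqno,oneside]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\def\TT{\mathbb T}\def\RR{\mathbb R}\def\EE{\mathbb E}
\def\KK{\mathcal K}\def\BB{\mathcal B}\def\GG{\mathcal G}
\def\gg{\mathfrak g}\def\mm{\mathfrak m}

\begin{document}
\title[Universality of the stochastic Navier-Stokes flow]{Universality of the stochastic Navier-Stokes flow in $L^3$ and global solutions with arbitrary dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the deterministic and stochastic Navier-Stokes equations on the three-dimensional torus with large data. We prove that every continuous map from a compact subset of $L^3$ to $L^3$ is a uniform limit of solution maps generated by forces in the first eigenspace of the Stokes operator. As a result, the stochastic flow driven by an additive noise in these twelve modes has full support among continuous maps. For time-periodic forces, every diffeomorphism of a closed manifold occurs, up to an arbitrarily small perturbation, on an attracting invariant manifold. In particular, the equations have hyperbolic strange attractors. We also construct forces with such dynamics for which every Leray-Hopf solution is eventually smooth. Under a small multiplicative noise, every Leray-Hopf martingale solution is then, at large times, regular and follows the prescribed dynamics with probability arbitrarily close to~$1$.
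\end{abstract}
\maketitle

\section{Introduction}

We study the stochastic incompressible Navier-Stokes equations (SNSE)
\begin{equation}\label{SNSE}
\begin{split}
&\partial_tu-\Delta u+\mathcal P((u\cdot\nabla)u)=f+\sigma(t,u)\dot W(t),\\
&\nabla\cdot u=0
\end{split}
\end{equation}
on $\TT^3$. Here $\mathcal P$ is the Leray projector, $f$ is a deterministic force, and $W$ is a cylindrical Wiener process. The initial velocity is divergence-free and has zero mean. It is not assumed to be small.

The theory of the SNSE goes back to Bensoussan and Temam~\cite{BeT}. Global martingale solutions were constructed in~\cite{FG}, and strong solutions in \cite{GZ,Ki,KXZ}, among many other works; for critical Besov spaces, see~\cite{AV}. In the critical space $L^3$, where the deterministic theory is due to Kato~\cite{K}, Kukavica and Xu~\cite{KX} proved that small data and a small multiplicative noise lead to a global solution with probability close to one. Local existence for large $L^3$ data was obtained in~\cite{AKX}. For large data, a suitable transport noise gives global regularity with high probability~\cite{FL,A}. In these global results, the dissipation eventually dominates and the flow is laminar.

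The model, however, is meant to describe turbulence, and one would like to know what global solutions can do outside of this regime. Ruelle and Takens~\cite{RT} proposed that they approach strange attractors. Positive Lyapunov exponents are known for Galerkin truncations of the two-dimensional SNSE~\cite{BP}. Complicated or arbitrary dynamics has been found for scalar parabolic equations~\cite{P}, periodically forced parabolic equations near a Hopf bifurcation~\cite{LWY}, the Boussinesq system~\cite{V}, and the Euler equations on manifolds of high dimension~\cite{Ta,To}. Forced viscous flows which perform computations were recently constructed in~\cite{O}. To our knowledge, no strange attractor has been shown to exist for the Navier-Stokes equations themselves with a steady or periodic force. In three dimensions there is the added difficulty that the solutions must be proved to remain regular.

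In this paper, we show that the flow of \eqref{SNSE} is universal, even when only the twelve lowest modes are forced. First, every continuous map on a compact subset of $L^3$ is a uniform limit of solution maps, and it lies in the support of the stochastic flow (Theorem~\ref{T1}). Second, every smooth diffeomorphism of a closed manifold is realized, up to a small perturbation, as the period map on an attracting manifold, and this persists under a bounded noise (Theorem~\ref{T2}). Third, the force may be chosen so that \emph{all} Leray-Hopf solutions become smooth and follow the prescribed dynamics. With a small multiplicative noise, this holds at large times with probability close to one (Theorem~\ref{T3}), which is a counterpart of almost global existence for arbitrary data and chaotic flows. We point out two limitations. The forces are large and designed for the purpose, and we do not treat steady forces. Also, for Gaussian noise our conclusions concern time intervals of arbitrary but finite length, so they do not give the sign of the Lyapunov exponent in that case.

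The approximate controllability by low modes \cite{AS1,Sh,N} steers each datum by its own force. Here a single force has to send infinitely many data to their respective targets. For finite-dimensional systems, such problems were studied in~\cite{AC,AS2}. In our setting, the difference of two solutions does not see the force directly, so it has to be steered through the nonlinear term. A shear flow of size $1/\tau$ that lasts for a time $\tau$ acts on the rest of the velocity as the linearized Euler flow. The key observation is that two parallel shears commute up to a compact Fourier multiplier, which is produced by the pressure. We prove that these multipliers and their conjugates generate \emph{all} compact operators. Next, we amplify one coordinate, let the quadratic term act for a short time, and undo the amplification. This gives a quadratic map, and compositions give all polynomial maps.

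Several of the tools have antecedents. The use of short, large impulses and of saturation follows \cite{AS1,GHM}. The role of the Lie algebra of the linearization is inspired by its finite-dimensional analog in~\cite{BP}. The high-frequency limit of our multipliers is a form of the anisotropic kinetic alpha effect~\cite{FSS}, and the generation of polynomial maps by shears is in the spirit of~\cite{AL}.

The paper is organized as follows. Section~\ref{sec2} contains the notation, the main results, and perturbation lemmas. In Section~\ref{sec3}, we identify the group generated by shear flows and prove Theorem~\ref{T1}. Theorems~\ref{T2} and~\ref{T3} are proven in Section~\ref{sec4}.

\section{Preliminaries and auxiliary results}\label{sec2}

\subsection{Notation and main results}

We take $\TT^3=\RR^3/2\pi\mathbb Z^3$ with the normalized measure. The symbols $L^p$ and $H^s$ stand for spaces of divergence-free fields with zero mean, and $\|v\|_{H^s}^2=\sum_k|k|^{2s}|\hat v_k|^2$. We write $\|\cdot\|_p$ for the $L^p$ norm, $\|\cdot\|$ for the $H^2$ norm, and $\BB_R$ for the closed ball of radius $R$ in $H^2$. Fields are real unless they are called complex; complex solutions serve only to apply Cauchy estimates. The expressions
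\[
\langle v,w\rangle=\int v\cdot w,\qquad B(v,w)=\mathcal P((v\cdot\nabla)w),\qquad B_Vv=B(V,v)+B(v,V)
\]
are extended bilinearly. Let $E_N$ be the space of real fields with frequencies $|k|\le N$, let $\Pi_N$ be the orthogonal projection onto it, and set $\mathcal T=\bigcup_NE_N$. Thus $E_1$ is spanned by the twelve fields $e_j\cos x_i$ and $e_j\sin x_i$ with $i\ne j$. The $C^r$ norm of a map on a ball is the supremum of the norms of its Fr\'echet derivatives of orders $0,\dots,r$.

A bounded set $\KK\subset L^3$ is \emph{admissible} if $\sup_{v\in\KK}t^{1/4}\|e^{t\Delta}v\|_6\to0$ as $t\to0$. Compact subsets of $L^3$ and bounded subsets of $L^p$, $p>3$, are admissible. A set is \emph{smoothly bounded} if it is bounded in every $H^s$.

For a real path $z\in C([0,T];H^4)$ with $z(0)=0$, put $|z|=\sup_t\|z(t)\|_{H^4}$ and consider
\begin{equation}\label{path}
\partial_tu-\Delta u+B(u,u)=f+\dot z,
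\end{equation}
understood as an equation for $u-z$. By the \emph{regular} solution we mean Kato's solution, which belongs to $C([0,T];L^3)\cap C((0,T];H^2)$. We denote the solution map by $S_t^{f,z}$ and omit superscripts that vanish.

\begin{Theorem}[Universality of the flow]\label{T1}
Let $\KK$ be either a compact subset of $L^3$, or a closed ball of $L^p$, $3<p<\infty$, with the weak topology. Let $\Phi\colon\KK\to L^3$ be continuous, and let $T,\epsilon>0$.

(i) There exists $f\in C_c^\infty((0,T);E_1)$ such that all data in $\KK$ have regular solutions on $[0,T]$ and
\[
\sup_{v\in\KK}\|S_T^fv-\Phi(v)\|_3<\epsilon .
\]

(ii) Let $Z$ be any $H^4$-valued Wiener process such that the support of $Z(1)$ contains $E_1$, and consider \eqref{path} with $f=0$ and $z=Z$. With positive probability, all data in $\KK$ have regular solutions on $[0,T]$ and
$\sup_{v\in\KK}\|S_T^{0,Z}v-\Phi(v)\|_3<\epsilon$.
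\end{Theorem}

For a finite set $\KK$, part (ii) states that every $n$-point motion of the SNSE is topologically irreducible. The approximation in (i) also holds with derivatives; see Corollary~\ref{Cr}.

\begin{Theorem}[Attractors with arbitrary dynamics]\label{T2}
Let $\varphi$ be a smooth diffeomorphism of a closed manifold $M$, and let $\mathcal N$ be a neighborhood of $\varphi$ in $\mathrm{Diff}^r(M)$, where $r\ge1$. Let $T>0$, and let $\KK$ be admissible. Then there exist a smooth $T$-periodic force $f\colon\RR\to E_1$ and $\eta,\delta_0>0$ with the following property. Assume that $z\in C([0,\infty);H^4)$ satisfies $\|z(t)-z(jT)\|_{H^4}\le\eta$ for $t\in[jT,(j+1)T]$ and $j\ge0$. Denote by $P_j$ the solution map of \eqref{path} over this interval.

(i) Every datum in $\KK$ has a global regular solution.

(ii) There are $C^r$ embeddings $\iota_j\colon M\to H^2$ and $\psi_j\in\mathcal N$ such that $P_j\circ\iota_j=\iota_{j+1}\circ\psi_j$. Every solution that starts within the $H^2$ distance $\delta_0$ of $\iota_0(M)$ is global, and the distance from $u(jT)$ to $\iota_j(M)$ is at most $2^{-j}$.

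(iii) If $z=0$, then $\iota_j$ and $\psi_j$ may be taken independent of $j$.
\end{Theorem}

For example, let $M=\TT^{2n}$, and let $\varphi$ be the product of $n$ copies of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. If $\mathcal N$ is small and $z=0$, then by structural stability the period map has a hyperbolic attractor on which it is conjugate to $\varphi$. For any $z$ as in the theorem, all the $\psi_j$ preserve an unstable cone field and expand it by a factor of $2$, and the $\iota_j$ constructed below are uniformly $C^1$-close to a fixed embedding. Hence every solution on the attractor has an $n$-dimensional space of linear perturbations that grow at least like $c\,2^{t/T}$ at the times $t=jT$. This covers every sufficiently small bounded random perturbation of the force.

For the last theorem, we assume that the noise coefficient is measurable and that its Hilbert-Schmidt norm as an operator into $H^4$ satisfies
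\begin{equation}\label{noise}
\|\sigma(t,u)\|_{l^2(H^4)}\le\epsilon_\sigma(1+\|u\|_2).
\end{equation}
This includes additive noise and spatially mollified linear multiplicative noise. A \emph{Leray-Hopf martingale solution} is an adapted, weakly continuous, analytically weak solution of \eqref{SNSE} on some stochastic basis with the following two properties. It belongs to $L^2(\Omega;L^\infty(0,t;L^2)\cap L^2(0,t;H^1))$ for every $t$, and almost surely
\begin{equation}\label{ito}
\|u(t)\|_2^2+2\int_s^t\|\nabla u\|_2^2\le\|u(s)\|_2^2+\int_s^t\bigl(2\langle f,u\rangle+\|\sigma\|_{l^2(L^2)}^2\bigr)+2\int_s^t\langle u,\sigma\,dW\rangle
\end{equation}
for a.e.\ $s$ and all $t>s$. For $\sigma=0$, this is the usual notion of a Leray-Hopf solution.

\begin{Theorem}[Long-time behavior of all Leray-Hopf solutions]\label{T3}
Let $\Phi\colon E_N\to E_N$ be smooth, with $\sup\|\Phi\|\le R-1$. Let $r\ge1$ and $\epsilon\in(0,1/2)$. There exist a smooth periodic force $f\colon\RR\to E_1$ and times $0=t_0<t_1<\cdots$, forming a periodic pattern with the same period, such that the following statements hold.

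(i) For $\sigma=0$, the solution map $P_j$ from $t_j$ to $t_{j+1}$ is defined on $\BB_R$, and $\|P_j-\Phi\circ\Pi_N\|_{C^r(\BB_R)}\le\epsilon$.

(ii) For $\sigma=0$, every Leray-Hopf solution is smooth for large times and satisfies $u(t_j)\in\BB_R$ and $u(t_{j+1})=P_j(u(t_j))$ for all large $j$.

(iii) Let $p_0\in(0,1)$ and $L\in\mathbb N$. If \eqref{noise} holds with $\epsilon_\sigma$ sufficiently small, then every Leray-Hopf martingale solution satisfies, for all large $j$,
\[
\mathbb P\Bigl[u\in C([t_j,t_{j+L}];H^2)\ \text{ and }\max_{j\le i<j+L}\|u(t_{i+1})-\Phi(\Pi_Nu(t_i))\|\le2\epsilon\Bigr]\ge1-p_0 .
\]
\end{Theorem}

The proof of Theorem~\ref{T2} uses only the closeness in (i). We may thus arrange that all Leray-Hopf solutions are eventually smooth while the period map has a hyperbolic strange attractor of any given even dimension.

\subsection{Auxiliary results}

We call $u$ a Leray-Hopf solution of \eqref{path} if it is a weakly continuous weak solution in $L^\infty L^2\cap L^2H^1$ and $v=u-z$ satisfies
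\begin{equation}\label{energy}
\|v(t)\|_2^2+2\int_s^t\|\nabla v\|_2^2\le\|v(s)\|_2^2+2\int_s^t\langle f+\Delta z-B(u,z),v\rangle
\end{equation}
for a.e.\ $s$ and all $t>s$. Let $u$ be a Leray-Hopf martingale solution and $z=\int_{s_0}^{\,\cdot}\sigma\,dW$. Apply It\^o's formula to $\langle u,z\rangle$ and $\|z\|_2^2$, and combine the results with \eqref{ito}. The stochastic integrals and the It\^o corrections cancel, and we obtain \eqref{energy}. Thus $u$ is almost surely a Leray-Hopf solution of \eqref{path} after the time $s_0$.

The next lemma collects classical facts. For (i)--(iv), see \cite{K,RRS}, and for the backward uniqueness in (ii), see~\cite{BT}. The terms with $z$ are spatially regular lower-order perturbations, and the proofs of (i)--(iii) apply to complex data.

\begin{Lemma}\label{classical}
(i) Let $\KK$ be an admissible set of complex fields. There is $t_*>0$ such that, for $f=0$ and $|z|\le1$, the solutions with data in $\KK$ exist on $[0,t_*]$. They are bounded in $C([0,t_*];L^3)$ and Lipschitz in $z$ in this norm, uniformly on $\KK$. For each $t\in(0,t_*]$, their values at time $t$ are bounded in $H^3$, and smoothly bounded if $z=0$.

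(ii) Let $f$ be smooth and $z=0$. A family of complex solutions bounded in $C([0,T];H^2)$ is bounded in $L^2(0,T;H^3)$, and it remains smoothly bounded if the data are. The map $S_T^f$ is holomorphic on the open subset of complex $H^2$ where it is defined, and its derivative is injective.

(iii) There is $c_0\in(0,1)$ such that the unforced solutions with complex data $\|v\|\le c_0$ are global and satisfy $\|S_tv\|\le c_0$.

(iv) If $u$ is a Leray-Hopf solution, \eqref{energy} holds from the time $s$, and $u(s)\in H^1$, then $u$ agrees with the regular solution issuing from $u(s)$ for as long as the latter exists. Moreover, there is $c_1>0$ such that if $f=0$, $|z|\le c_1$, and $\|u\|_2\le c_1$ on $[0,2]$, then $u\in C([1,2];H^2)$ and $\|u(2)\|\le1$.
\end{Lemma}

\begin{Lemma}[Stability]\label{stab}
Let $\tilde u=U+w\in C([0,T];H^2)\cap L^2(0,T;H^3)$ be a complex field that solves \eqref{path} up to an error $e\in L^1(0,T;H^2)$. Assume that $U$ is real and $\int_0^T(\|U\|_{C^3}+\|w\|^2)\,dt\le K$. If
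\[
\delta=\|u_0-\tilde u(0)\|+\int_0^T\|e\|\,dt
\]
is sufficiently small in terms of $K$, then the solution $u$ with the datum $u_0$ exists on $[0,T]$, and $\sup_t\|u-\tilde u\|\le C_K\delta$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{stab}]
The difference $\rho=u-\tilde u$ solves $\partial_t\rho-\Delta\rho+B_U\rho+B_w\rho+B(\rho,\rho)=-e$. Since $U$ is real and divergence-free, $|\mathrm{Re}(B_U\rho,\rho)_{H^2}|\le C\|U\|_{C^3}\|\rho\|^2$. Also, $\|B(v,v')\|_{H^1}\le C\|v\|\|v'\|$. Therefore,
\[
\frac d{dt}\|\rho\|^2+\|\rho\|_{H^3}^2\le C\bigl(\|U\|_{C^3}+\|w\|^2+\|\rho\|^2\bigr)\|\rho\|^2+2\|e\|\|\rho\|.
\]
While $\|\rho\|$ is small, the quartic term is absorbed on the left. We conclude by Gr\"onwall's lemma and continuity.
\end{proof}

We say that $S_T^f$ is \emph{uniformly defined} on $\KK$ if the solutions with data in $\KK$ exist on $[0,T]$ and form a bounded subset of $C([t,T];H^2)$ for every $t>0$.

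\begin{Lemma}\label{cont}
Let $f\in C_c^\infty((0,T);E_1)$, and let $S_T^f$ be uniformly defined on an admissible set $\KK$ of complex fields. Then $S_T^{f,z}$ is defined on $\KK$ for small $|z|$, and $\sup_{v\in\KK}\|S_T^{f,z}v-S_T^fv\|\to0$ as $|z|\to0$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{cont}]
Fix $t\in(0,t_*]$ such that $f=0$ on $[0,t]$. By Lemma~\ref{classical}(i) and interpolation between $L^3$ and $H^3$, the claim holds at the time $t$. On $[t,T]$, apply Lemma~\ref{stab} to $\tilde u=u^f+z$, where $u^f$ is the solution for $z=0$. The error $-\Delta z+B_{u^f}z+B(z,z)$ is $O(|z|)$ in $L^1H^2$ by Lemma~\ref{classical}(ii).
\end{proof}

\section{Approximation of maps by the flow}\label{sec3}

Throughout this section, $H^2$ is the complex space. An operator is \emph{real} if it preserves real fields.

\subsection{The group generated by shear flows}

A \emph{shear mode} is a field $a\cos(q\cdot x)$ or $a\sin(q\cdot x)$, where $q\in\mathbb Z^3\setminus\{0\}$, $a\in\RR^3$, and $a\cdot q=0$. For a shear mode $V$, we have
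\[
B_Vv=(V\cdot\nabla)v+(2\mathcal P-I)((v\cdot\nabla)V).
\]
This is a bounded perturbation of a transport operator. Hence $B_V$ generates a strongly continuous group on $H^s$ for every $s\in\mathbb N$. Let $\GG$ be the group generated by all the operators $e^{tB_V}$ on $H^2$, and let $\overline\GG$ be its closure in the operator norm.

Denote by $Y_k$ the two-dimensional space of fields $be^{ik\cdot x}$ with $b\in\mathbb C^3$ and $b\cdot k=0$. We identify such a field with $b$, and write $p_k$ for the orthogonal projection onto $k^\perp$. For real $a\perp q$, let $B_{a,q}$ be the operator $B_V$ with $V=ae^{iq\cdot x}$. It is a complex combination of the operators of two shear modes, and it vanishes on $Y_k$ if $k\parallel q$. Otherwise, for $b\in Y_k$, $\alpha=a\cdot k$, and $\beta=b\cdot q$,
\begin{equation}\label{Baq}
B_{a,q}b=i\Bigl(\alpha b+\beta a-2\alpha\beta\frac{k+q}{|k+q|^2}\Bigr)\in Y_{k+q},
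\qquad
(B_{a,q}b)\cdot q=i\alpha\beta\,\frac{|k|^2-|q|^2}{|k+q|^2}.
\end{equation}

\begin{Lemma}\label{group}
If $F$ is a real compact operator on $H^2$, then $e^F\in\overline\GG$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{group}]
Let $\gg_\RR$ be the set of real compact operators $F$ such that $e^{tF}\in\overline\GG$ for all $t\in\RR$. The Lie product formulas for sums and commutators of bounded operators converge in norm. Hence $\gg_\RR$ is a closed Lie algebra, and it is invariant under conjugation by $\GG$. We show that $\gg=\gg_\RR+i\gg_\RR$ contains all compact operators.

\emph{Step 1: A compact commutator.} Applying \eqref{Baq} twice, we obtain
\[
B_{a,-q}B_{a,q}b=-p_k\Bigl(\alpha^2b+\alpha\beta a-\alpha\beta\,\frac{(|k|^2-|q|^2)a+2\alpha q}{|k+q|^2}\Bigr).
\]
Thus $m_{a,q}=[B_{a,q},B_{a,-q}]$ is a multiplier, that is, it preserves every $Y_k$. Its block vanishes for $k\parallel q$, and otherwise
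\begin{equation}\label{mult}
m_{a,q}(k)b=(a\cdot k)(b\cdot q)\,p_k\Bigl(2a-\sum_\pm\frac{(|k|^2-|q|^2)a\pm2(a\cdot k)q}{|k\pm q|^2}\Bigr).
\end{equation}
As $|k|\to\infty$, we have $\sum_\pm|k\pm q|^{-2}=2|k|^{-2}+O(|k|^{-4})$ and $\sum_\pm\pm|k\pm q|^{-2}=O(|k|^{-3})$. Hence $m_{a,q}(k)=O(|k|^{-1})$, and $m_{a,q}$ is compact.

Let $A$ and $A'$ be the operators $B_V$ for $V=a\cos(q\cdot x)$ and $V=a\sin(q\cdot x)$, respectively. Then $F=[A,A']=\frac i2m_{a,q}$. On smooth fields, and then by density,
\[
e^{sA}e^{sA'}e^{-sA}e^{-sA'}-I=\int_0^s\!\!\int_0^se^{s_1A}e^{s_2A'}Fe^{(s-s_2)A'}e^{-s_1A}e^{-sA'}\,ds_2\,ds_1 .
\]
The groups and their adjoints are strongly continuous, and $F$ is compact. Therefore, the right side equals $s^2F+o(s^2)$ in norm. Taking $s^2=t/n$ and the $n$-th power of the group commutator, we get $e^{tF}\in\overline\GG$ for $t>0$. Exchanging $A$ and $A'$ covers $t<0$. Thus $m_{a,q}\in\gg$.

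\emph{Step 2: Isolating one frequency.} Let $\mm$ be the closed Lie algebra of multipliers in $\gg$. By \eqref{mult}, the multipliers $(4n)^{-1}m_{a,nq}$ converge blockwise, as $n\to\infty$, to
\[
A_{a,q}(k)b=(a\cdot k)(b\cdot q)\,p_ka .
\]
The restriction of $\mm$ to finitely many blocks is finite-dimensional, and thus closed. By scaling and density, it contains the restriction of $A_{a,q}$ for all $a,q\in\RR^3$ with $a\perp q$. Fix $k$. We make three observations.

(a) The blocks $A_{a,q}(k)$ span $\mathfrak{gl}(Y_k)$. Indeed, for real $c,d\perp k$, take $a=c+k/|k|$ and $q=d-(c\cdot d)k/|k|$. Then $a\perp q$ and $A_{a,q}(k)b=|k|(b\cdot d)c$.

(b) For every $k'\ne k$, there is $m\in\mm$ such that $m(k')=0$ and $m(k)$ is not scalar. If $k'\nparallel k$, choose $a\perp k'$ that is neither orthogonal nor parallel to $k$, and any nonzero $q\perp a$. Then $A_{a,q}(k')=0$, while $A_{a,q}(k)$ has rank one. If $k'=\lambda k$, use (a) to choose $A_1,A_2,A_3$ in the span of the $A_{a,q}$ with $[A_1(k),A_2(k)]=A_3(k)\ne0$. By homogeneity, $[A_1,A_2]-\lambda A_3$ vanishes at $k'$, and at $k$ it equals the nonzero traceless matrix $(1-\lambda)A_3(k)$. Since $\{m\in\mm:m(k')=0\}$ is an ideal, its blocks at $k$ include all of $\mathfrak{sl}(Y_k)$.

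(c) Some element of $\mm$ has finitely many nonzero blocks, and its block at $k$ is nonzero and traceless. By (a), choose $m,m'\in\mm$ with $m(k)=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $m'(k)=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ in some basis. The operator $\mathrm{ad}\,m$ on $\mm$ acts blockwise, with norms tending to zero, so it is compact. Apply to $m'$ its Riesz projection for the eigenvalue $2$. The result belongs to $\mm$ and equals $m'(k)$ at $k$. It vanishes at every $k'$ with $\|\mathrm{ad}\,m(k')\|<2$.

Start with the element from (c). Using (b), bracket it successively with elements that vanish at the other points of its support, keeping the block at $k$ nonzero. We obtain a nonzero traceless element supported at $k$ alone. By (a), $\gg$ contains $\mathfrak{sl}(Y_k)$, extended by zero to the other blocks.

\emph{Step 3: Connecting the frequencies.} Let $F\in\mathfrak{sl}(Y_k)$. Since $F$ is of finite rank with smooth factors, $t\mapsto e^{tB_V}Fe^{-tB_V}\in\gg$ is differentiable in norm. Hence $[B_{a,q},F]\in\gg$. Let $k'\nparallel k$, $q=k'-k$, and $F'\in\mathfrak{sl}(Y_{k'})$. Then
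\[
[F',[B_{a,q},F]]=F'B_{a,q}F\in\gg .
\]
Choose $a\neq0$ orthogonal to both $k$ and $q$. By \eqref{Baq}, $B_{a,q}b=i(b\cdot q)a$, so the block of $B_{a,q}$ from $Y_k$ to $Y_{k'}$ is nonzero. As $F$ and $F'$ vary, the products $F'B_{a,q}F$ span $\mathrm{Hom}(Y_k,Y_{k'})$. Taking commutators, we see that $\gg$ contains every traceless operator with finitely many nonzero blocks. These operators are dense among the compact ones, because a trace can be removed by subtracting an arbitrarily small multiple of $\Pi_N$ with $N$ large.
\end{proof}

\subsection{Attainable maps}

Let $\Phi\colon H^2\to H^2$ be bounded and uniformly continuous on bounded sets. We call $\Phi$ \emph{attainable} if, for every smoothly bounded set $\mathcal S$ of complex fields and every $\epsilon>0$, there are $\tau\in(0,\epsilon)$ and $f\in C_c^\infty((0,\tau);E_1)$ such that the solutions with data in $\mathcal S$ are bounded in $C([0,\tau];H^2)$ and
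\[
\sup_{v\in\mathcal S}\|S_\tau^fv-\Phi(v)\|\le\epsilon .
\]
By Lemma~\ref{classical}(ii), the set $S_\tau^f\mathcal S$ is again smoothly bounded, so another map may be attained on it afterwards. Hence compositions of attainable maps are attainable. So are their limits, if the convergence is uniform on smoothly bounded sets and the limit is bounded and uniformly continuous on bounded sets.

\begin{Lemma}[Affine maps]\label{affine}
The following maps are attainable:

(i) translations by elements of $\mathcal T$;

(ii) real linear maps of $E_N$ with positive determinant, extended by the identity to $E_N^\perp$;

(iii) the maps $F\Pi_N$, where $F$ is any real linear map of $E_N$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{affine}]
Let $\mathcal E$ be the set of real $\phi\in H^2$ such that $v\mapsto v+t\phi$ is attainable for all $t\in\RR$. It is a closed linear space. For $\phi\in E_1$, take $f=\tau^{-1}\chi(t/\tau)\phi$, where $\chi\in C_c^\infty(0,1)$ and $\int\chi=1$. Lemma~\ref{stab} with $\tilde u=w=v+\int_0^tf$ gives $S_\tau^fv=v+\phi+O(\tau)$. Thus $E_1\subset\mathcal E$.

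We claim that $e^{-B_V}$ is attainable for every shear mode $V\in\mathcal E$. First attain the translation by $V/\tau$ with an error at most $\tau$, and then let the solution evolve without a force for the time $\tau$. If $q$ is the frequency of $V$, then $U=\tau^{-1}e^{-|q|^2t}V$ is an exact unforced solution. Set
\[
w=e^{-\theta(t)B_V}v,\qquad\theta(t)=\tau^{-1}\int_0^te^{-|q|^2s}\,ds\le1 .
\]
Then $\tilde u=U+w$ solves the equation up to the error $-\Delta w+B(w,w)$. This error is bounded in $H^2$ uniformly in $\tau$ and $v\in\mathcal S$, and $\int_0^\tau\|U\|_{C^3}\le C$. Since $\theta(\tau)=1+O(\tau)$, Lemma~\ref{stab} gives $u(\tau)=U(\tau)+e^{-B_V}v+O(\tau)$. We finish by attaining the translation by $-U(\tau)$, and the claim follows.

Conjugating a translation by $e^{tB_V}$ shows that $e^{tB_V}\mathcal E\subset\mathcal E$ for such $V$. Differentiating in $t$, we find that the trigonometric polynomials in $\mathcal E_{\mathbb C}=\mathcal E+i\mathcal E$ are invariant under $B_{a,q}$ whenever $|q|=1$. By \eqref{Baq},
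\[
B_{e_1,e_2}\bigl(e_3e^{ix_1}\bigr)=ie_3e^{i(x_1+x_2)},\qquad
B_{e_1-e_2,e_3}\bigl(e_3e^{i(x_1+x_2)}\bigr)=i(e_1-e_2)e^{i(x_1+x_2+x_3)}.
\]
Permuting the coordinates, we get $Y_{(1,1,1)}\subset\mathcal E_{\mathbb C}$. Now assume that $Y_k\subset\mathcal E_{\mathbb C}$, where $k$ does not lie on a coordinate axis, and let $|q|=1$. Take $a\neq0$ in the plane of $k$ and $q$, with $a\perp q$. If $b$ is normal to this plane, then $B_{a,q}b$ is a nonzero multiple of $b$. If $b\ne0$ lies in the plane, then $(B_{a,q}b)\cdot q\ne0$, because $|k|\ne|q|$. Hence $Y_{k+q}\subset\mathcal E_{\mathbb C}$. The lattice points off the axes are connected by unit steps, and every other nonzero lattice point is adjacent to one of them. This proves (i).

By (i) and the claim, every element of $\GG$ is attainable, and thus so is every element of $\overline\GG$. A matrix with positive determinant is a product of real exponentials, so Lemma~\ref{group} gives (ii). For (iii), consider the map that equals $F+\delta I$ on $E_N$ and $\delta D$ on $E_{N'}\cap E_N^\perp$, extended by the identity. Here $D$ is the identity or a reflection, chosen to make the determinant positive. These maps converge to $F\Pi_N$ uniformly on smoothly bounded sets as $\delta\to0$ and $N'\to\infty$.
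\end{proof}

\begin{Lemma}[Polynomial maps]\label{poly}
If $h\colon E_N\to E_N$ is a real polynomial map, then $h\circ\Pi_N$ is attainable.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{poly}]
We first treat the maps $Q_{c,d}(v)=v+\langle v,c\rangle^2d$, where $c,d\in\mathcal T$ and $\langle c,d\rangle=0$. Let $\xi=(\sin x_2,0,\sin x_1)$ and $\zeta=B(\xi,\xi)=(0,0,\cos x_1\sin x_2)$. Note that $\langle\xi,\xi\rangle=1$ and $\langle\zeta,\xi\rangle=0$. For a large $\Lambda$, put $y=\langle v,\xi\rangle$ and $Gv=v+\Lambda y\xi$. Attain $G$ with an error at most $\Lambda^{-1}$, and let the solution evolve without a force for the time $\Lambda^{-2}$. Compare it with
\[
\tilde u=v+\Lambda y\xi-t\Lambda^2y^2\zeta .
\]
The terms of order $\Lambda^2$ in the equation cancel, so the error is $O(\Lambda)$ in $H^2$. Also, $\int_0^{\Lambda^{-2}}\|\tilde u\|^2\le C$. Lemma~\ref{stab} with $U=0$ yields
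\[
u(\Lambda^{-2})=Gv-y^2\zeta+O(\Lambda^{-1}).
\]
The inverse $G^{-1}v=v-\frac\Lambda{1+\Lambda}\langle v,\xi\rangle\xi$ is attainable, is bounded uniformly in $\Lambda$, and fixes $\zeta$. Applying it and letting $\Lambda\to\infty$, we see that $Q_{\xi,-\zeta}$ is attainable. The maps in Lemma~\ref{affine}(ii) act transitively on the pairs consisting of a nonzero functional and a nonzero vector in its kernel. By conjugation, every $Q_{c,d}$ is attainable.

Let $\mathcal R$ be the set of real scalar polynomials $\pi$ on $E_N$ such that
\[
\Sigma_{\pi,d}(v)=v+\pi(\Pi_Nv)\,d
\]
is attainable for all $d\in\mathcal T\cap E_N^\perp$. It is a linear space, and it contains the affine functions by Lemma~\ref{affine}. Given $\pi\in\mathcal R$ and $d$, choose $c\in\mathcal T\cap E_N^\perp$ with $\langle c,c\rangle=1$ and $\langle c,d\rangle=0$. Then
\[
\Sigma_{\mp\pi,c}\circ Q_{c,d}\circ\Sigma_{\pm\pi,c}(v)=v+\bigl(\langle v,c\rangle\pm\pi(\Pi_Nv)\bigr)^2d .
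\]
The composition of these two maps with $Q_{c,-2d}$ is $\Sigma_{2\pi^2,d}$. Thus $\mathcal R$ is closed under squaring, and it contains all polynomials.

Finally, let $J\colon E_N\to\mathcal T\cap E_N^\perp$ be a linear injection. Apply $\Pi_N$, and then $v\mapsto v+Jh(\Pi_Nv)$, which is a composition of the maps $\Sigma_{\pi,d}$. Follow this by a map from Lemma~\ref{affine}(iii) that vanishes on $E_N$ and equals $J^{-1}$ on $JE_N$. The result is $h\circ\Pi_N$.
\end{proof}

We now pass to rough data and a prescribed time.

\begin{Lemma}\label{rough}
Let $h\colon E_N\to E_N$ be a real polynomial map, $\KK$ an admissible set of complex fields, and $T,\epsilon>0$. There is $f\in C_c^\infty((0,T);E_1)$ such that $S_T^f$ is uniformly defined on $\KK$ and $\sup_{v\in\KK}\|S_T^fv-h(\Pi_Nv)\|\le\epsilon$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{rough}]
Let $\delta>0$ be small; the implied constants below do not depend on it. First let the solutions evolve without a force for the time $\delta$. By Lemma~\ref{classical}(i), $S_\delta\KK$ is smoothly bounded. The equation and the $L^3$ bound give $\Pi_NS_\delta v=\Pi_Nv+O(\delta)$. Next, attain $\delta\Pi_N$ with an error at most $\delta^2$. At a time $T_1<T/2$, we then have $u(T_1)=\delta\Pi_Nv+O(\delta^2)$. By Lemma~\ref{stab}, the unforced continuation satisfies
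\[
u(t)=\delta e^{(t-T_1)\Delta}\Pi_Nv+O(\delta^2),\qquad T_1\le t\le T .
\]
All these states form a smoothly bounded set. On it, attain $w\mapsto h(\delta^{-1}e^{-(T-T_1)\Delta}\Pi_Nw)$ with an error at most $\delta$ in a time $\tau<\delta$. Switch on the corresponding force at $T-\tau$. Then $u(T)=h(\Pi_Nv)+O(\delta)$.
\end{proof}

\begin{Corollary}\label{Cr}
Let $\Phi\colon E_N\to E_N$ be smooth, $\KK$ a real admissible set, $r\ge1$, and $R,T,\epsilon>0$. There are $f\in C_c^\infty((0,T);E_1)$ and $\eta>0$ such that $S_T^f$ is uniformly defined on $\KK\cup\BB_R$ and, for all $|z|\le\eta$,
\[
\sup_{v\in\KK}\|S_T^{f,z}v-\Phi(\Pi_Nv)\|+\|S_T^{f,z}-\Phi\circ\Pi_N\|_{C^r(\BB_R)}\le\epsilon .
\]
\end{Corollary}

\begin{proof}[Proof of Corollary~\ref{Cr}]
Approximate $\Phi$ by a polynomial map $h$ in $C^r$ on a large ball of $E_N$. Apply Lemmas~\ref{rough} and~\ref{cont} to the union of $\KK$ and the complex ball of radius $R+1$. The difference $S_T^{f,z}-h\circ\Pi_N$ is holomorphic and arbitrarily small on this ball, so the Cauchy estimates bound its derivatives on $\BB_R$.
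\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The set $\KK$ is admissible. It is a compact space on which the Fourier coefficients are continuous and separate points. By a partition of unity and the Stone-Weierstrass theorem, $\Phi$ is uniformly approximated in $L^3$ by maps $h\circ\Pi_N$, with $h$ polynomial. Lemma~\ref{rough} gives (i). By Lemma~\ref{cont}, the conclusion of (ii) holds whenever $|Z-\int_0^{\,\cdot}f|$ is small. The path $\int_0^{\,\cdot}f$ takes values in the support of $Z(1)$. Hence it belongs to the support of the law of $Z$ in $C([0,T];H^4)$, and this event has positive probability.
\end{proof}

\section{Global solutions with prescribed dynamics}\label{sec4}

\subsection{Invariant manifolds}

We use the graph transform, as in~\cite{HPS}. The argument is short because the limiting map is infinitely contracting in the normal directions.

\begin{proof}[Proof of Theorem~\ref{T2}]
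Embed $M$ into some $E_N$, and let $\pi$ be the nearest point retraction of a tubular neighborhood in $E_N$ onto $M$. Choose a smooth $\Phi\colon E_N\to E_N$ with $\Phi=\varphi\circ\pi$ near $M$ and $\sup\|\Phi\|\le R-1$ for some $R$. Apply Corollary~\ref{Cr} with $r+1$ in place of $r$ and with $\epsilon<1$ to be chosen, and extend $f$ periodically. Each $P_j$ maps $\KK\cup\BB_R$ into $\BB_R$, which proves (i).

For $v\in H^2$ near $M$, put $y(v)=\pi(\Pi_Nv)\in M$ and $w(v)=v-y(v)$. On a fixed neighborhood of $M$, every $P=P_j$ satisfies
\begin{equation}\label{close}
y\circ P=\varphi\circ y+O(\epsilon),\qquad w\circ P=O(\epsilon)\qquad\text{in }C^{r+1}.
\end{equation}
Let $\delta>0$ be small, and let $g\colon M\to H^2$ satisfy $\|g\|_{C^{r+1}}\le\delta$. Define
\[
\psi_g(x)=y\bigl(P(x+g(x))\bigr),\qquad g^+(\psi_g(x))=w\bigl(P(x+g(x))\bigr).
\]
By \eqref{close}, $\psi_g=\varphi+O(\delta+\epsilon)$ in $C^{r+1}$, so $\psi_g$ is a diffeomorphism in $\mathcal N$. Thus $g^+$ is well defined, and $\|g^+\|_{C^{r+1}}\le C\epsilon\le\delta/2$ once $\epsilon\ll\delta$. By construction, $P\circ(\mathrm{id}+g)=(\mathrm{id}+g^+)\circ\psi_g$.

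Let $x\in M$ and $\|v\|\le\delta$. The maps $w\circ P$ and $g^+\circ y\circ P$ have Lipschitz constants $O(\epsilon)$, and they agree at $x+g(x)$. Therefore,
\begin{equation}\label{contract}
\bigl\|w(P(x+v))-g^+\bigl(y(P(x+v))\bigr)\bigr\|\le C\epsilon\|v-g(x)\|\le\tfrac12\|v-g(x)\| .
\end{equation}
Set $g_0=0$, define $g_{j+1}=g_j^+$ using $P_j$, and put $\iota_j=\mathrm{id}+g_j$ and $\psi_j=\psi_{g_j}$. The $\iota_j$ are embeddings when $\delta$ is small. Iterating \eqref{contract} gives (ii) with $\delta_0=\delta/2$.

If $z=0$, take $v=\tilde g(x)$ in \eqref{contract}. This shows that $g\mapsto g^+$ is a contraction in $C^0$. Thus the $g_j$ converge in $C^0$, and by interpolation in $C^r$. The limit is a fixed point which satisfies \eqref{contract}, and (iii) follows.
\end{proof}

\subsection{Leray-Hopf solutions}

To capture all Leray-Hopf solutions, we insert a long interval without forcing into each period. Its length depends on the size of the forces. The state has to be recovered after this interval, which requires a new and much larger force. We avoid a circular choice by using the latter force only rarely.

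\begin{proof}[Proof of Theorem~\ref{T3}]
Write $\Pi=\Pi_N$. By Corollary~\ref{Cr}, there is a time-one map $G_0$ that is $\epsilon$-close to $\Phi\circ\Pi$ in $C^r(\BB_R)$.

\emph{Step 1: Storing the state at a small amplitude.} For a small $\kappa>0$, Lemma~\ref{rough} gives a time-one map $G$ that is $\kappa$-close to $\frac12\Pi$ on the complex ball of radius $R+2$. Let $\BB'$ be the complex ball of radius $R+1$. On $\BB'$, the first two derivatives of $G-\frac12\Pi$ are $O(\kappa)$. Hence $G$ maps $\BB'$ into itself with the Lipschitz constant $0.6$. It has a real fixed point $v_*=O(\kappa)$, and we may assume that $\|v_*\|\le c_0/2$.

The operator $A=DG(v_*)=\frac12\Pi+O(\kappa)$ has a real spectral projection $\Pi_*=\Pi+O(\kappa)$. Let $E_*$ be its range and $A_*=A|_{E_*}$. For small $\kappa$, we have $\|A_*^{-1}\|\le2.1$ and $\|A(I-\Pi_*)\|=O(\kappa)$. Let $v\in\BB'$ and $x_j=G^j(v)-v_*$. Then $x_j=O(0.6^j)$ and $x_{j+1}=Ax_j+O(\kappa\,0.36^j)$. Since $2.1\cdot0.36<1$, summation gives
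\begin{equation}\label{store}
A_*^{-j}\Pi_*x_j=\Pi v+O(\kappa),\qquad(I-\Pi_*)x_j=O(0.4^j),
\end{equation}
uniformly in $j$ and $v\in\BB'$. We fix $\kappa$ sufficiently small in terms of $\Phi$, $R$, $r$, and $\epsilon$.

\emph{Step 2: The unforced interval and the recovery.} Let $K$ bound the $L^2$ norms of the forces that generate $G_0$ and $G$. Choose $\Theta>2$ such that
\begin{equation}\label{Theta}
(K+3)e^{2-\Theta}\le c_1/2 .
\end{equation}
By Lemma~\ref{classical}, the unforced map $S_\Theta$ is holomorphic near $v_*$, and $DS_\Theta(v_*)$ is injective. Since $E_*$ is finite-dimensional, there are $N'\ge N$ and a real linear map $F\colon E_{N'}\to E_*$ such that $F\Pi_{N'}DS_\Theta(v_*)=I$ on $E_*$. For $J\in\mathbb N$, define the affine map
\[
\ell(w)=\Pi A_*^{-J}F\Pi_{N'}(w-S_\Theta v_*).
\]
For large $J$, Taylor's formula and \eqref{store} give $S_\Theta G^J(v)-S_\Theta v_*=DS_\Theta(v_*)\Pi_*x_J+O(0.4^J)$, with a constant that may depend on $\Theta$. As $2.1\cdot0.4<1$, we get
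\[
\ell\circ S_\Theta\circ G^J=\Pi+O(\kappa)\qquad\text{on }\BB'
\]
once $J$ is sufficiently large, with the constant from \eqref{store} up to a fixed factor. Fix such $J$. By the Cauchy estimates and the choice of $\kappa$, the map $\Phi\circ\ell\circ S_\Theta\circ G^J$ is $\epsilon/2$-close to $\Phi\circ\Pi$ in $C^r(\BB_R)$.

The map $S_\Theta\circ G^J$ sends $\BB_R$ into $\BB_1$ and has bounded derivatives. By Corollary~\ref{Cr}, there is a time-one map $G_1$ so close to $\Phi\circ\ell$ in $C^r(\BB_1)$ that
\begin{equation}\label{reset}
G_1(\BB_1)\subset\BB_{R-1/2},\qquad\|G_1\circ S_\Theta\circ G^J-\Phi\circ\Pi\|_{C^r(\BB_R)}\le\epsilon .
\end{equation}
Let $K_1$ bound the $L^2$ norm of its force, and choose $n\in\mathbb N$ with $K_1e^{-n}\le1$.

One period of $f$ consists of the forces for $G_1\circ S_\Theta\circ G^J$, followed by $n$ copies of the force for $G_0$. Let $T$ be its length. Let the $t_j$ be the endpoints of these $n+1$ blocks, repeated periodically. Then (i) holds. If $\bar t$ is the starting time of one of the unforced intervals of length $\Theta$, the force of $G_1$ is absent from $[\bar t-n,\bar t\,]$. Hence
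\begin{equation}\label{memory}
\int_{-\infty}^{\bar t}e^{-(\bar t-t)}\|f(t)\|_2\,dt\le K+1 .
\end{equation}

\emph{Step 3: Capturing the weak solutions.} Let $u$ be a Leray-Hopf solution of \eqref{path} on an interval starting at $s$. Assume that $z(s)=0$, $|z|\le\eta\le1$, and that \eqref{energy} holds from $s$. The Poincar\'e and Gr\"onwall inequalities give
\begin{equation}\label{decay}
\|(u-z)(t)\|_2\le e^{-(1-C\eta)(t-s)}\|u(s)\|_2+\int_s^te^{-(1-C\eta)(t-t')}\bigl(\|f(t')\|_2+C\eta\bigr)\,dt' .
\end{equation}
Suppose that $\|u(s)\|_2\le e^{m}$, where $m\geq0$. Take $\bar t\in[s+m,s+m+T]$ as in \eqref{memory}. If $\eta$ is sufficiently small in terms of $m$ and $f$, then \eqref{Theta}, \eqref{memory}, and \eqref{decay} show that $\|u\|_2\le c_1$ on $[\bar t+\Theta-2,\bar t+\Theta]$. By Lemma~\ref{classical}(iv), $u$ is regular on $[\bar t+\Theta-1,\bar t+\Theta]$, and $u(\bar t+\Theta)\in\BB_1$. From then on, it agrees with the regular solution for as long as the latter exists.

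If $z=0$, then \eqref{reset} and (i) show that the regular solution is global and lies in $\BB_R$ at all the later times $t_j$. This proves (ii). For $z\ne0$, apply Lemma~\ref{cont} to $G_1$ on $\BB_1$, and to the $n+1$ maps $P_j$ on $\BB_R$. We conclude that there is $\eta>0$, depending only on $m$, $f$, and $\epsilon$, with the following property. As long as $|z|\le\eta$ and $t_i\ge s+m+2T$, the solution is regular on $[t_i,t_{i+1}]$, and
\begin{equation}\label{follow}
u(t_i)\in\BB_R,\qquad\|u(t_{i+1})-\Phi(\Pi u(t_i))\|\le2\epsilon .
\end{equation}

\emph{Step 4: Multiplicative noise.} Let $u$ be a Leray-Hopf martingale solution, and assume $\epsilon_\sigma\le1/2$. By Fubini's theorem, for a.e.\ deterministic $s$, the inequality \eqref{ito} holds almost surely from $s$. Taking expectations and using \eqref{noise}, we get
\[
\EE\|u(t)\|_2^2\le\EE\|u(s)\|_2^2+\int_s^t\Bigl(\|f\|_2^2+1-\frac12\EE\|u\|_2^2\Bigr)dt' .
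\]
Thus $\EE\|u(t)\|_2^2\le C_f$ for all large $t$, where $C_f$ depends only on $f$. Choose $m\geq0$ so that $C_fe^{-2m}\le p_0/2$, and let $\eta$ be as in Step~3.

For a large $j$, select such a time $s$ in $[t_j-m-2T-1,\,t_j-m-2T]$, and set $z(t)=\int_s^t\sigma\,dW$ on $[s,t_{j+L}]$. The length of this interval is at most $m+(L+2)T+1$. By the Markov and Doob inequalities,
\[
\mathbb P\bigl[\|u(s)\|_2>e^m\bigr]\le\frac{p_0}2,\qquad
\mathbb P\bigl[|z|>\eta\bigr]\le\frac{C\epsilon_\sigma^2(1+C_f)(m+(L+2)T+1)}{\eta^2}.
\]
The second bound is at most $p_0/2$ if $\epsilon_\sigma$ is sufficiently small, independently of $j$ and $u$. Outside of these two events, $u$ is regular on $[t_j,t_{j+L}]$ and satisfies \eqref{follow} for $j\le i<j+L$. This proves (iii).
\end{proof}

\end{document}
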